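\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp range of LWP for NLS on $\T^d$]{The sharp range of local well-posedness for the nonlinear Schr\"odinger equation on the torus}
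\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all mass-supercritical powers for which the Schr\"odinger equation on $\T^d$ with nonlinearity $\pm|u|^au$ is locally well-posed at the critical regularity $s_c$. This holds exactly when $a$ is an even integer or $s_c<a+\frac72$. For non-algebraic powers, the previously known range was $s_c<a+1$. The same threshold holds at every positive subcritical regularity. The well-posedness proof also applies on $\R^d$, where the threshold had been reached in general dimension only for $a\ge\frac12$ and $s>s_c$.

The main new ingredient is an estimate for the time regularity of $|u|^au$. It fails for general functions, and its proof uses the equation to control the set where $u$ and $\nabla u$ are both small.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem and main results}

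We consider the Cauchy problem
\begin{equation}
\begin{cases}
iu_t+\Delta u=\pm|u|^au=:\cN(u)\\
u(0)=u_0\in H^s(\T^d)
\end{cases}\tag{NLS}\label{eq:NLS}
\end{equation}
on $\T^d=(\R/2\pi\Z)^d$, where $d\ge1$ and $a>0$. The lowest regularity allowed by scaling is
\[
s_c=\frac d2-\frac2a.
\]
Unless $a$ is an even integer, $\cN$ is singular at the origin, and this limits $s$ from above. In high dimensions the two restrictions compete. Kwak and Kwon \cite{KK} proved that \eqref{eq:NLS} is locally well-posed in $H^{s_c}(\T^d)$ when $0<s_c<1+a$. We find the exact upper limit.

\begin{thm}\label{thm:LWP}
Let $s>0$ and $s\ge s_c$. Assume that $s<a+\frac72$ or that $a$ is an even integer. Then \eqref{eq:NLS} is locally well-posed in $H^s(\T^d)$. The same holds with $\R^d$ in place of $\T^d$.
\end{thm}

The precise statement, including the uniqueness class, is Proposition \ref{prop:LWP}. At and above the threshold, even existence fails.

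\begin{thm}\label{thm:ill}
Assume that $a$ is not an even integer, and let $s\ge\max\{s_c,a+\frac72\}$. For every $\varepsilon>0$ and $T>0$, \eqref{eq:NLS} has no solution in $C([0,T];H^s(\T^d))$ with $u_0=\varepsilon\sin x_1$.
\end{thm}

The two theorems settle the critical problem for all mass-supercritical powers.

\begin{cor}\label{cor:iff}
Let $a>\frac4d$. Then \eqref{eq:NLS} is locally well-posed in $H^{s_c}(\T^d)$ if and only if $a$ is an even integer or $s_c<a+\frac72$.
\end{cor}

\begin{rem}
For $d\le12$, critical well-posedness thus holds for every $a>\frac4d$. This was known for $d\le7$. For $d\ge13$, it fails exactly when $a$ is not an even integer and
\[
\frac{d-7-\sqrt{(d-7)^2-32}}4\le a\le\frac{d-7+\sqrt{(d-7)^2-32}}4.
\]
\end{rem}

\begin{rem}
On $\R^d$, Pineau and Taylor \cite{PT} proved non-existence for some data in $C_c^\infty$ in the range of Theorem \ref{thm:ill}. Hence Theorem \ref{thm:LWP} is sharp there as well. We do not address the case $s=0$.
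\end{rem}

\subsection{Previous works}

The periodic theory starts with Bourgain \cite{B}. Scale-invariant Strichartz estimates on tori are due to Bourgain, Bourgain--Demeter \cite{BD}, and Killip--Vi\c{s}an \cite{KV}. For algebraic nonlinearities, critical well-posedness was obtained by Herr, Tataru, and Tzvetkov \cite{HTT} and extended in \cite{W,KV}, among other works. Lee \cite{L} treated non-algebraic powers $a\ge2$ on $\T^3$. Kwak and Kwon \cite{KK} reached all dimensions and small powers, under the condition $0<s_c<1+a$, by means of a bilinear estimate for potentials with spacetime Besov regularity. The later global theory \cite{Kw} and probabilistic theory \cite{Luo} stay within this range.

On $\R^d$, regularities above $1+a$ were first obtained by trading two space derivatives for one time derivative. See Kato \cite{Ka}, the fractional versions \cite{P,UW}, and the $H^2$-critical result \cite{CFH}. Cazenave, Dickstein, and Weissler \cite{CDW} used odd data to show that some upper bound on $s$ is necessary.

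The number $a+\frac72$ was identified by Pineau and Taylor \cite{PT}. Besides the non-existence result above, they proved well-posedness in $H^s(\R^d)$ for
\begin{equation}\label{eq:PT}
\max\{0,s_c\}<s<\min\{a+\tfrac72,\,2a+3\},
\end{equation}
with $2a+3$ improved to $3a+3$ when $d=1$. The upper bound in \eqref{eq:PT} is sharp for $a\ge\frac12$. They asked for the sharp threshold for smaller $a$, and they did not treat the torus or the endpoint $s=s_c$. Their argument rests on the fact that $|u|^au$ has almost $1+a+\frac1r$ derivatives in $L^r$. This phenomenon goes back to Bourdaud--Meyer \cite{BM} and Oswald \cite{O}.

\subsection{New estimates and proofs of the main results}

Put $p=1+a$. As in \cite{PT}, we split the part of $\cN(u)$ at spatial frequency $N$ according to its time frequency $\tau$. For $|\tau|\ll N^2$ the equation is elliptic, and we need $s-2$ space derivatives of $\cN(u)$ in $L^2$. This gives the condition $s<p+\frac52=a+\frac72$. For $|\tau|\gtrsim N^2$ we need $s/2$ time derivatives, which gives $s<2p+1=2a+3$. There are two obstacles to going further.

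The first is that Strichartz estimates on $\T^d$ lose derivatives, and at the critical regularity no loss is affordable. We prove a composition estimate (Proposition \ref{prop:comp}) from which the term linear in the high frequencies has been removed. What remains is superlinear, and this absorbs the loss. The linear term is handled by a variant of the bilinear estimate of \cite{KK}. The elliptic part of the solution is kept out of the atomic space used in \cite{HTT,KK} and is measured in Lebesgue norms.

The second obstacle is that the count of time derivatives is sharp for general functions, as $u=\sin t$ shows. The worst functions vanish simply on a hypersurface close to $\{t=\mathrm{const}\}$. Solutions cannot behave this way, because $\partial_tu=i\Delta u$ on their zero set. Where $u$ vanishes and $\partial_tu$ does not, the Hessian of $u$ is nonzero. So $\nabla u$ is small only on a thin set, and away from that set, averaging in space weakens the singularity. Proposition \ref{prop:key} makes this quantitative by a stopping time argument. For $a<\frac12$ it improves $2p+1$ to exactly $p+\frac52$.

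Solutions are then constructed by compactness and compared in $L^2$, following the scheme of \cite{KK}. To keep track of time regularity for large data, we cut off each frequency on its own time scale.

Section \ref{sec:prelim} contains notations and linear estimates. The two composition estimates are proved in Section \ref{sec:comp}. Theorem \ref{thm:LWP} is proved in Section \ref{sec:LWP}, and Theorem \ref{thm:ill} in Section \ref{sec:ill}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

In Sections \ref{sec:prelim}--\ref{sec:LWP} we fix $d,a,s$ as in Theorem \ref{thm:LWP}, and $\M$ is $\T^d$ or $\R^d$. Functions on $\T^d$ are viewed as periodic functions, and convolutions are taken over Euclidean space. We write $\cL=i\partial_t+\Delta$, and $|z|=|t|^{1/2}+|x|$ for $z=(t,x)$. The derivatives $\cN',\cN''$ are real derivatives, and $\chi_E$ is the indicator of a set $E$. The letters $K,L,M,N,R$ denote numbers in $\{1,2,4,\dots\}$.

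\subsubsection*{Exponents}
Set
\[
p=1+a,\quad a_*=\min\{1,a\},\quad m=\lceil p\rceil+1,\quad \kappa=\min\{p,1+\tfrac1m\},\quad n=2s+\tfrac4a.
\]
Then $an>4$ and $n\ge d$, with $n=d$ in the critical case. We treat a subcritical problem as a critical one in the fictitious dimension $n$. For $\alpha\ge-2/a$, define $q_\alpha$ and $\bar q_\alpha$ by
\begin{equation}\label{eq:q}
\frac{n+2}{q_\alpha}=\frac n{\bar q_\alpha}=\frac2a+\alpha.
\end{equation}
Thus $q_{-2/a}=\infty$, $q_{s+1}=\bar q_s=2$, and $q_{s+\sigma+2}$ is the dual exponent of $q_{s-\sigma}$. H\"older's inequality will often be used with
\begin{equation}\label{eq:holder}
\frac1{q_{\gamma+2}}=\frac{p-k}{q_0}+\frac k{q_{\gamma/k}}\qquad(0<k\le p).
\end{equation}
For functions on $\R\times\M$ we use the translation invariant norms
\[
\norm f_q=\sup_{t_0\in\R}\norm f_{L^q([t_0,t_0+1]\times\M)}.
\]
Mixed norms $L^qL^r=L^q_tL^r_x$ are taken over $\R\times\M$.

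\subsubsection*{Fourier truncations}
Fix an even function $\varphi\in C_c^\infty(-2,2)$ that equals $1$ on $[-1,1]$ and is non-increasing on $[0,\infty)$. Let $P_{\le N}$ have symbol $\varphi(|\xi|/N)$. Put $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$, and $P_{>N}=1-P_{\le N}$. If $y$ is one of the variables $t,x_1,\dots,x_d$, then $P^y_{\le\Lambda}$ is the multiplier $\varphi(\cdot/\Lambda)$ in that variable, and $P^y_{>\Lambda}=1-P^y_{\le\Lambda}$. Since $P_{>N}$ annihilates $\prod_jP^{x_j}_{\le N/(2d)}f$, we have
\begin{equation}\label{eq:directions}
\norm{P_{>N}f}_q\les\sum_{j=1}^d\norm{P^{x_j}_{>N/(2d)}f}_q.
\end{equation}
Bernstein's inequalities remain true with $n$ in place of $d$, and we use them in that form.

Suppose that the spacetime Fourier support of $f$ lies in one of the regions
\[
\{|\tau|\le N^2/8,\ N/2\le|\xi|\le2N\},\qquad\{|\tau|\ge16N^2,\ |\xi|\le2N\}.
\]
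On each of them, $(\tau+|\xi|^2)^{-1}$ agrees with the Fourier transform of a kernel of $L^1$ norm $O(N^{-2})$. (For the second, decompose dyadically in $\tau$.) Hence
\begin{equation}\label{eq:elliptic}
\norm f_q\les N^{-2}\norm{\cL f}_q,\qquad\norm f_{L^\infty L^2}\les N^{-2}\norm{\cL f}_{L^\infty L^2}.
\end{equation}
If $\zeta:\R\to[0,1]$ has total variation at most $2$, then $\norm{\zeta(\cdot+h)-\zeta}_{L^r}\les|h|^{1/r}$. Therefore
\begin{equation}\label{eq:commutator}
\norm{[P^t_{>\Lambda},\zeta]f}_{L^rL^2}\les\Lambda^{-1/r}\norm f_{L^\infty L^2}\qquad(r=1,2).
\end{equation}

\subsection{Function spaces}

We use frequency envelopes in the sense of Tao \cite{T}. An \emph{envelope} is a positive sequence $c=(c_L)\in\ell^2$ with $c_L\le\max\{L/N,N/L\}^\delta c_N$ for all $L,N$. Here $\delta\in(0,1)$ is small in terms of the finitely many exponents in use. Implicit constants may depend on an upper bound for $\norm c_{\ell^2}$.

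\begin{defn}
Let $0<\beta\le s$ and let $c$ be an envelope. We call $w=\sum_Lw_L$ a \emph{decomposition of order $\beta$} if each $w_L$ has Fourier support in $\{|\xi|\le2L\}$ and
\begin{equation}\label{eq:dec}
\norm{w_L}_{q_\alpha}\les c_LL^{-\alpha}\qquad(-2/a\le\alpha\le\beta).
\end{equation}
It is \emph{parabolic} if the Fourier support of $w_L$ also lies in $\{|\tau|\le32L^2\}$. For functions of $x$ alone, we use the same definition with $L^{\bar q_\alpha}(\M)$ norms.

The space $B^\beta$ has the norm $\inf(\sum_LL^{2\beta}\norm{w_L}_{q_\beta}^2)^{1/2}$. The infimum is over all representations $w=\sum w_L$ with these parabolic Fourier supports. We write $B^\beta(I)$ for its restriction to $I\times\M$.
\end{defn}

Subscripts always refer to a given decomposition; for instance, $w_{\le M}=\sum_{L\le M}w_L$. It suffices to check \eqref{eq:dec} at the two endpoints. By Bernstein's inequality, each nonzero $w\in B^\beta$ has a parabolic decomposition of order $\beta$ with $\norm c_{\ell^2}\les\norm w_{B^\beta}$. Summing \eqref{eq:dec} gives
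\begin{equation}\label{eq:sums}
\begin{aligned}
\norm{w_{\ge M}}_{q_\alpha}&\les c_MM^{-\alpha}&&(0<\alpha\le\beta),\\
\norm{w_{\le M}}_{q_\alpha}&\les c_MM^{-\alpha}&&(\alpha<0).
\end{aligned}
\end{equation}
At $\alpha=0$ we use the real interpolation identity $(L^{q_\alpha},L^{q_{-\alpha}})_{1/2,2}=L^{q_0,2}$ for small $\alpha>0$; see \cite[Chapters 3 and 5]{BL}. As $q_0>2$, it gives
\begin{equation}\label{eq:critical}
\Big\|\sum_{L\in S}w_L\Big\|_{q_0}\les\norm c_{\ell^2(S)}
\end{equation}
for every set $S$ of dyadic numbers. The same holds for functions of $x$ alone, since $\bar q_0>2$.

\begin{lem}\label{lem:potential}
Let $w$ have a parabolic decomposition of order $\beta$, let $0<\theta<a_*\min\{1,\beta\}$, and put $\rho=\frac{n+2}{2+\theta}$. If $V=|w|^a$ or $V=\cN'(w)$, then for all $R$ and $z$,
\begin{equation}\label{eq:potential}
\norm{V(\cdot+z)-V}_\rho\les(1+R|z|)c_R^{a_*}R^{-\theta}.
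\end{equation}
Moreover, let $k$ be a real measure in the time variable with $\int(1+R|t|^{1/2})\,d|k|\les1$. If $k*f=0$ and $q_{\gamma+2}\ge1$, then
\begin{equation}\label{eq:cancel}
\norm{k*(\cN'(w)f)}_{q_{\gamma+2}}\les c_R^{a_*}R^{-\theta}\norm f_{q_{\gamma-\theta}}.
\end{equation}
\end{lem}

\begin{proof}
Let $\alpha=\theta/a_*$ and $w^z=w(\cdot+z)$. Then
\[
\norm{w^z-w}_{q_\alpha}\les\sum_L\min\{1,L|z|\}c_LL^{-\alpha}\les(1+R|z|)c_RR^{-\alpha}.
\]
Also $|V(\cdot+z)-V|\les(|w^z|+|w|)^{a-a_*}|w^z-w|^{a_*}$. H\"older's inequality and \eqref{eq:critical} give \eqref{eq:potential}. For \eqref{eq:cancel}, take $V=\cN'(w)$ and write
\[
k*(Vf)(t)=\int\big(V(t-t')-V(t)\big)f(t-t')\,dk(t').\qedhere
\]
\end{proof}

\subsection{Strichartz and bilinear estimates}

For a function $\phi$ from an interval to a normed space, let
\[
\norm\phi_{V^q}=\sup_t\norm{\phi(t)}+\sup_{t_0<\dots<t_k}\Big(\sum_j\norm{\phi(t_j)-\phi(t_{j-1})}^q\Big)^{1/q}.
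\]
For a set $S$ of frequencies, let $P_S$ be the sharp projection onto $S$. We only use unions of the unit cubes $\square_k=k+[0,1)^d$, $k\in\Z^d$. The following is a version of the space $Y^0$ of \cite{HTT}:
\[
\norm v_Y^2=\sum_{k\in\Z^d}\norm{e^{-it\Delta}P_{\square_k}v}^2_{V^2(\R;L^2)}.
\]
We have $Y\hookrightarrow L^\infty L^2$. The norm is invariant under time translations. All the above multipliers are bounded on $Y$, and so is the modulation cutoff $P^{\rm mod}_{>\Lambda}=e^{it\Delta}P^t_{>\Lambda}e^{-it\Delta}$.

If $P_{\le N}f\in L^1L^2$ for all $N$, let $\norm f_{Y'}$ be the supremum of $|\int f\bar v\,dxdt|$ over all $v$ with bounded spatial frequency support and $\norm v_Y\le1$. Testing against $v$ for which each $e^{-it\Delta}P_{\square_k}v$ is a step function gives, as in \cite{HTT},
\begin{equation}\label{eq:duhamel}
\norm u_Y\les\norm{u(0)}_{L^2}+\norm{\cL u}_{Y'},\qquad\norm f_{Y'}\le\norm f_{L^1L^2}.
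\end{equation}

We use the Strichartz estimate
\[
\norm{e^{it\Delta}P_{\le R}f}_{L^q([0,1]\times\M)}\les R^{\frac d2-\frac{d+2}q}\norm f_{L^2}\qquad\big(q>\tfrac{2(d+2)}d\big),
\]
proved in \cite{B,BD,KV} for $\T^d$ and in \cite{Str} for $\R^d$. By interpolation with $L^2$, the loss is an arbitrarily small power of $R$ when $2\le q\le\frac{2(d+2)}d$. So the estimate also holds with $n$ in place of $d$, both in the exponent and in the range of $q$. Now use Galilean invariance and the embedding of $V^2$ into the atomic space $U^q$ for $q>2$ \cite{HHK}. For every cube $C$ of side $O(R)$, we obtain
\begin{equation}\label{eq:strichartz}
\norm{P_Cv}_{q_{s-\sigma}}\les R^\sigma\norm{P_Cv}_Y\qquad(0<\sigma\le n/2).
\end{equation}
By duality, if $f$ vanishes for $|t|>1$, then
\begin{equation}\label{eq:dual}
\norm{P_Nf}_{Y'}\les N^\sigma\norm{P_Nf}_{q_{s+\sigma+2}}.
\end{equation}
For $q\ge2$ we have $\int\norm{\phi(t+h)-\phi(t)}^qdt\le|h|\norm\phi_{V^2}^q$. With Bernstein's inequality, this gives
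\begin{equation}\label{eq:modulation}
\norm{P^{\rm mod}_{>\Lambda}P_Cv}_q\les\Lambda^{-1/q}R^{\frac n2-\frac nq}\norm{P_Cv}_Y.
\end{equation}

The next lemma is a variant of the bilinear estimate of Kwak and Kwon \cite[Section 3]{KK}. We include a proof, which uses the strip decomposition of \cite{HTT}.

\begin{lem}\label{lem:bilinear}
For $0<\beta\le s$ we have $\int_{[-1,1]\times\M}|w|^a|v|^2\les\norm w_{B^\beta}^a\norm v_Y^2$. Consequently, if $w$ has a parabolic decomposition, then for $T\le1$ and every $N_0$,
\begin{equation}\label{eq:small}
\int_{[-T,T]\times\M}|w|^a|v|^2\les\big(TN_0^2+\norm c^a_{\ell^2(L>N_0)}\big)\norm v_Y^2.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $\norm w_{B^\beta}=1$ and, by Fatou's lemma, that $v$ has bounded spatial frequency support. Take $\theta,\rho$ as in Lemma \ref{lem:potential}, and put $\sigma=\theta/2$ and $q=q_{s-\sigma}$. Then $\frac1\rho+\frac2q=1$.

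Let $|w|^a=\sum_RV_R$ be the Littlewood--Paley decomposition associated with $P^t_{\le R^2}P_{\le R}$. We have $\norm{V_R}_\rho\les R^{-2\sigma}$, by \eqref{eq:potential} for $R>1$ and by \eqref{eq:sums} for $R=1$. Choose a Schwartz function $\psi(t)\ge\chi_{[-1,1]}(t)$ with Fourier support in $[-1,1]$. It suffices to bound $\sum_R|\int\psi V_R|v|^2|$. We use
\[
\Big|\int\psi V_Rv_1\overline{v_2}\Big|\les R^{-2\sigma}\norm{v_1}_q\norm{v_2}_q.
\]

Tile frequency space by cubes of side $R$. Only pairs of cubes $C,C'$ at distance $O(R)$ from each other contribute. Put $v_k=\norm{P_{\square_k}v}_Y$. For cubes within $O(R)$ of the origin, apply \eqref{eq:strichartz} to each dyadic shell and use the Cauchy--Schwarz inequality. These pairs contribute $O\big(\sum_{|k|\les R}(\langle k\rangle/R)^\sigma v_k^2\big)$.

Now let $C$ have center $\xi_0$ with $|\xi_0|\gg R$, and put $\Lambda=(|\xi_0|/R)^{1/2}$. Split $P_Cv$ and $P_{C'}v$ at modulation $\Lambda R^2$. By \eqref{eq:strichartz} and \eqref{eq:modulation}, the terms with a factor of high modulation contribute $O(\Lambda^{-1/q}\norm{P_Cv}_Y\norm{P_{C'}v}_Y)$.

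In the remaining term, frequencies $\xi\in C$ and $\xi'\in C'$ interact only if $\big||\xi|^2-|\xi'|^2\big|\les\Lambda R^2$. This forces $|(\xi-\xi')\cdot\xi_0|/|\xi_0|\les R/\Lambda$. Group the unit cubes of $C$ and $C'$ into strips $S$ normal to $\xi_0$, of width $1+R/\Lambda$. Each strip interacts with $O(1)$ others. Counting unit cubes gives
\[
\norm{P_Sv}_\infty\les R^{n/2}(R^{-1}+\Lambda^{-1})^{1/2}\norm{P_Sv}_Y.
\]
Interpolating with \eqref{eq:strichartz} for $\sigma/2$, we get $\norm{P_Sv}_q\les R^\sigma(R^{-1}+\Lambda^{-1})^{\sigma'}\norm{P_Sv}_Y$ for some $\sigma'\in(0,1/q]$. Altogether,
\[
\Big|\int\psi V_R|v|^2\Big|\les\sum_{|k|\les R}\Big(\frac{\langle k\rangle}R\Big)^\sigma v_k^2+\sum_{|k|\gg R}\Big(\frac1R+\Big(\frac R{|k|}\Big)^{1/2}\Big)^{\sigma'}v_k^2.
\]
The sum over $R$ is $O(\norm v_Y^2)$.

For \eqref{eq:small}, apply this to $w_{>N_0}$ and use $\norm{w_{\le N_0}}_\infty^a\les N_0^2$.
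\end{proof}

\section{Composition estimates}\label{sec:comp}

\subsection{Estimates in one variable}

The first lemma measures the set where a function is close to a simple zero. The use of $q$-variation for such questions comes from the theory of superposition operators; see \cite{BLS}.

\begin{lem}\label{lem:hardy}
Let $1\le q<\infty$ and $\mu>0$. For a compact interval $J$ and $f\in C^1(J;\CC)$,
\begin{equation}\label{eq:hardy}
\int_{J\cap\{|f|\le\mu|f'|\}}|f'|^q\les\min\{\mu,|J|\}\norm{f'}^q_{V^q(J)}.
\end{equation}
Next let $y$ be one of $t,x_1,\dots,x_d$. Let $f=\sum f_L$ be a finite sum of functions on $\R\times\M$ or $\M$, where $f_L$ has $y$-frequencies $O(\Lambda_L)$ and $\Lambda_L\ge1$. Then
\begin{equation}\label{eq:hardy2}
\norm{\mu\,\partial_yf\cdot\chi_{\{|f|\le\mu|\partial_yf|\}}}_q\les\sum_L(\mu\Lambda_L)^{1+1/q}\norm{f_L}_q.
\end{equation}
\end{lem}

\begin{proof}
The bound with $|J|$ is trivial. Fix $\epsilon>0$. Moving from left to right, let $y_i$ be the next point where $|f'|\ge\epsilon$. Let $y_i'$ be the first later point where $|f'-f'(y_i)|=\frac12|f'(y_i)|$, or the right endpoint of $J$ if there is none. Then continue from $y_i'$. By uniform continuity, this gives finitely many non-overlapping intervals $[y_i,y_i']$ covering $\{|f'|\ge\epsilon\}$. By construction, $\sum_i|f'(y_i)|^q\les\norm{f'}_{V^q}^q$.

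On $[y_i,y_i']$ we have $|f'|\le\frac32|f'(y_i)|$, and $\mathrm{Re}(f/f'(y_i))$ has derivative at least $\frac12$. So $\{|f|\le\mu|f'|\}$ has measure at most $6\mu$ in this interval. Summing and letting $\epsilon\to0$ proves \eqref{eq:hardy}.

If $|J|\ge\Lambda^{-1}$, then
\[
\norm\phi_{V^q(J)}\les\Lambda^{1/q}\big(\norm\phi_{L^q(J)}+\Lambda^{-1}\norm{\phi'}_{L^q(J)}\big).
\]
To see this, bound an increment of $\phi$ by H\"older's inequality if its interval is shorter than $\Lambda^{-1}$, and by Sobolev's inequality on that interval otherwise. Apply this to $\phi=\partial_yf_L$, on intervals of length $1$ in $t$ or $2\pi$ in $x_j$. Then \eqref{eq:hardy} and Minkowski's inequality give \eqref{eq:hardy2}.
\end{proof}

Let $\Delta_h^m$ be the $m$-th forward difference with step $h$. Put $\kappa_j=\min\{p,m/j\}$ for $2\le j<m$, and $\kappa_m=\kappa$. Then
\begin{equation}\label{eq:kappa}
\kappa\le\kappa_j\le p,\qquad j\kappa_j\ge p+1.
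\end{equation}

\begin{lem}\label{lem:pointwise}
Let $g\in C^m(\R;\CC)$ and $G_j(y)=|h|^j\sup_{|y'-y|\le m|h|}|g^{(j)}(y')|$. Then
\begin{equation}\label{eq:pointwise}
|\Delta_h^m\cN(g)-\cN'(g)\Delta_h^mg|\les|hg'|^p\min\Big\{1,\frac{|hg'|}{|g|}\Big\}+\sum_{j=2}^mG_0^{p-\kappa_j}G_j^{\kappa_j}.
\end{equation}
\end{lem}

\begin{proof}
Fix $y$. We have $G_0\le|g(y)|+mG_1$ and $G_1\le|hg'(y)|+mG_2$.

Suppose that $|g(y)|\le2m\max_{1\le j\le m}G_j$. Then $G_0\les|hg'(y)|$, or $G_0\les G_j$ for some $j\ge2$. In both cases the trivial bound $O(G_0^p)$ suffices.

Otherwise $|g|\sim G_0$ on $[y-m|h|,y+m|h|]$, and $X_j=G_j/G_0\le1$. Apply the chain rule to the $m$-th derivative of $\cN(g)-\cN'(g(y))g$. It bounds the left side of \eqref{eq:pointwise} by a multiple of
\[
G_0^p\Big(X_1X_m+\sum_{k\ge2}\ \sum_{j_1+\dots+j_k=m}X_{j_1}\cdots X_{j_k}\Big),
\]
where all $j_i\ge1$. By Young's inequality, $X_1X_m\le X_1^{m+1}+X_m^{1+1/m}$ and $X_{j_1}\cdots X_{j_k}\le\sum_iX_{j_i}^{m/j_i}$. So the bracket is $O(X_1^m+\sum_{j\ge2}X_j^{\kappa_j})$. Finally, $X_1^m\les|hg'(y)/g(y)|^{p+1}+X_2^{\kappa_2}$ because $m\ge p+1$.
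\end{proof}

The important feature of the next estimate is that the power $\kappa$ of the envelope exceeds $1$.

\begin{prop}\label{prop:comp}
Let $w$ have a decomposition of order $\beta$. Take either $y=x_j$ and $\omega=1$, or, if the decomposition is parabolic, $y=t$ and $\omega=2$. Assume that
\begin{equation}\label{eq:range}
r=q_{\gamma+2}>1,\qquad0<\gamma<\omega\Big(p+\frac1r\Big).
\end{equation}
\begin{enumerate}
\item If $\gamma\le\kappa\beta$ and $\Lambda\ge64mM^\omega$, then $\norm{P^y_{>\Lambda}\cN(w_{\le M})}_r\les c_M^\kappa M^{-\gamma}$.
\item If $\gamma<\beta$ and $\Lambda\sim M^\omega$, then
\[
\norm{\cN(w)-\cN(w_{\le M})}_r+\norm{P^y_{>\Lambda}\cN(w)}_r\les c_M^\kappa M^{-\gamma},\qquad\norm{\cN(w)}_r\les c_1^\kappa.
\]
\end{enumerate}
The same holds for functions of $x$ alone, with $r=\bar q_{\gamma+2}$.
\end{prop}

\begin{proof}
(1) Let $g=w_{\le M}$, and let $\Phi$ be the kernel of $P^y_{\le32mM^\omega}$. Consider the operator $f\mapsto(-1)^m\int\Phi(h)\Delta_h^mf\,dh$, with differences taken in $y$. Its symbol vanishes for frequencies up to $32M^\omega$ and equals $1$ beyond $64mM^\omega$. In particular it annihilates $g$. Since $\Phi$ is real,
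\[
\norm{P^y_{>\Lambda}\cN(g)}_r\les\int|\Phi(h)|\,\norm{\Delta_h^m\cN(g)-\cN'(g)\Delta_h^mg}_r\,dh.
\]
We apply Lemma \ref{lem:pointwise}. Powers of $\langle M^\omega h\rangle$ are absorbed by the decay of $\Phi$.

If $f$ has $y$-frequencies $O(\Lambda')$, convolution with a reproducing kernel gives
\[
\sup_{|y'-y|\le m|h|}|\partial_y^jf(y')|\les(\Lambda')^j\langle\Lambda'h\rangle^2\int\frac{\Lambda'|f(y'')|}{\langle\Lambda'(y-y'')\rangle^2}\,dy''.
\]
Hence $\norm{G_0}_{q_0}\les\langle M^\omega h\rangle^2$ by \eqref{eq:critical}. By \eqref{eq:kappa}, $\gamma/\kappa_j\le\beta$ and $\gamma/\kappa_j<\omega j$. So for $j\ge2$,
\[
\norm{G_j}_{q_{\gamma/\kappa_j}}\les\langle M^\omega h\rangle^{m+2}\sum_{L\le M}\Big(\frac LM\Big)^{\omega j}c_LL^{-\gamma/\kappa_j}\les\langle M^\omega h\rangle^{m+2}c_MM^{-\gamma/\kappa_j}.
\]
By \eqref{eq:holder}, this settles the sum in \eqref{eq:pointwise}.

The first term in \eqref{eq:pointwise} is at most $\sum_{k\ge0}2^{1-k}|h\partial_yg|^p\chi_{\{|g|\le2^k|h\partial_yg|\}}$. Apply \eqref{eq:hardy2} with $q=pr=q_{\gamma/p}$ and $\mu=2^k|h|$. The $L^r$ norm of this term is then bounded by a multiple of
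\[
\sum_{k\ge0}2^{-k+k/r}\Big(\sum_{L\le M}(|h|L^\omega)^{1+\frac1{pr}}c_LL^{-\gamma/p}\Big)^p\les|M^\omega h|^{p+\frac1r}c_M^pM^{-\gamma},
\]
where we used \eqref{eq:range}.

(2) Choose $\epsilon\in(0,2)$ with $\gamma+\epsilon\le\beta$. By \eqref{eq:sums},
\[
\norm{\cN(w)-\cN(w_{\le M})}_r\les\norm{w_{>M}}^p_{q_{\gamma/p}}+\norm{w_{\le M}}^a_{q_{-\epsilon/a}}\norm{w_{>M}}_{q_{\gamma+\epsilon}}\les c_M^pM^{-\gamma},
\]
and $\norm{\cN(w)}_r=\norm w^p_{q_{\gamma/p}}\les c_1^p$. The latter bounds $P^y_{>\Lambda}\cN(w)$ when $M\les1$. For large $M$, combine the former with (1), replacing $M$ by a fixed small multiple of it.

The proof for functions of $x$ alone is identical.
\end{proof}

\subsection{An estimate for approximate solutions}

For $a<\frac12$ we need more time regularity than \eqref{eq:range} allows. The following is the main estimate of the paper.

\begin{prop}\label{prop:key}
Let $0<a<\frac12$, and let $w$ have a parabolic decomposition of order $\beta\ge1$. Assume that
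\[
2p<\gamma<\min\{p+\tfrac52,\ \beta+a\},\qquad r=q_{\gamma+2}\in(1,2].
\]
Let $g=w_{\le M}$, $\lambda\in[0,1]$, and $\cR=\cL g-\lambda\cN(g)$. Let $\varpi:\R\to(0,1]$ satisfy $\varpi(t)\le(1+M^2|t-t'|)\varpi(t')$. If $N\sim M$ and $32M^2\le\Lambda\les M^2$, then
\begin{equation}\label{eq:key}
\norm{\varpi^pP^t_{>\Lambda}P_{\le N}\cN(g)}_r\les c_M^pM^{-\gamma}+\norm{M^{-2}\varpi\cR}_{pr}^p.
\end{equation}
\end{prop}

The example $g=\sin t$ on $\R\times\T^d$ shows that the last term cannot be omitted when $\gamma>2p+\frac2r$.

\begin{proof}
Put $\alpha=\gamma/p$ and $q=pr=q_\alpha$. Since $\beta+a\le p\beta$ and $p+\frac52<3p+\frac1r$, we have
\begin{equation}\label{eq:alpha}
\alpha\le\beta,\qquad2<\alpha<3+1/q.
\end{equation}
Let $\cQ_R$ be the tiling of $\R\times\M$ by the lattice translates of $[0,R^{-2})\times[0,2\pi/R)^d$. These tilings are nested, and we call their elements cubes. Let $3Q\subset\R^{1+d}$ be the concentric box whose sides are three times those of $Q$. Sums over cubes are taken within an arbitrary fixed slab $[j,j+1)\times\M$, $j\in\Z$. Write $g_R=w_{\le R}$ and $\bD=(\partial_t,\nabla^2)$. Let $\eta>0$ be a small constant depending only on $d$.

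\medskip
\emph{Step 1: Reduction to a positive function.}
Let $W=|g|^{a-1}|\partial_tg|^2$, with $W=0$ where $g=0$. Decompose dyadically according to the size of $|g|/|\partial_tg|$ and use \eqref{eq:hardy}. For each $x$ and each interval $J$, this gives
\begin{equation}\label{eq:Wint}
\int_JW\,dt\les\sum_{\mu\in2^\Z}\mu^{a-1}\min\{\mu,|J|\}\norm{\partial_tg}^p_{V^p(J)}\les|J|^a\norm{\partial_tg}^p_{V^p(J)}.
\end{equation}
The function $g(\cdot,x)$ is analytic, so it vanishes identically or has isolated zeros. Hence, as distributions,
\[
\partial_t^2\cN(g)=\cN'(g)\partial_t^2g+\cN''(g)(\partial_tg,\partial_tg),
\]
and the last term is $O(W)$.

The kernel of $P^t_{>\Lambda}\partial_t^{-2}$ is real, annihilates $\partial_t^2g$, and is $O_j(M^{-2}\langle M^2t\rangle^{-j})$ for all $j$. Choose $\theta\in(0,a)$ with $\gamma-\theta\le\beta$. By \eqref{eq:cancel} and $\gamma<4$, the term $\cN'(g)\partial_t^2g$ contributes to \eqref{eq:key} at most a multiple of
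\[
M^{-4}c_M^aM^{-\theta}\norm{\partial_t^2g}_{q_{\gamma-\theta}}\les c_M^pM^{-\gamma}.
\]
Let $\overline W$ equal the average of $W$ on each cube of $\cQ_M$. The other term contributes pointwise $O(M^{-4}\Psi_M*\overline W)$, where $\Psi_L(z)=L^{d+2}(1+L|z|)^{-d-10}$. By the assumption on $\varpi$, it suffices to prove
\begin{equation}\label{eq:goal}
M^{-4}\norm{\varpi^p\overline W}_r\les c_M^pM^{-\gamma}+\norm{M^{-2}\varpi\cR}_q^p.
\end{equation}

\medskip
\emph{Step 2: Control of oscillations.}
For $R\le M$ and $Q\in\cQ_R$, we construct numbers $\Gamma(Q)\ge0$ such that
\begin{gather}
\Big(\sum_{Q\in\cQ_R}|Q|\Gamma(Q)^q\Big)^{1/q}\les c_RR^{2-\alpha},\label{eq:G1}\\
\sup_{Q}\big(R^2|w_R|+R|\nabla w_R|+|\bD w_R|+R^{-2}|\partial_t^2g_R|\big)\le\Gamma(Q),\label{eq:G2}
\end{gather}
and such that each of $f=\partial_tg_R$ and $f=\bD g_R$ satisfies
\begin{equation}\label{eq:G3}
\osc_{3Q}f\le\eta\inf_{3Q}|f|\qquad\text{or}\qquad\sup_{3Q}|f|\le\Gamma(Q).
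\end{equation}

Let $\Omega(Q)=\sup_{3Q}\sum_{L\le R}R^{-2}L^4\,\Psi_L*|w_L|$. This supremum is comparable to the infimum over $3Q$. As $\alpha<4$, it follows that $\Omega$ satisfies \eqref{eq:G1}. By convolution with reproducing kernels, the left side of \eqref{eq:G2} is $O(\Omega(Q))$, and on $3Q$ we have
\[
R^{-2}|\partial_tf|+R^{-2}|\nabla^2f|+R^{-3}|\partial_t\nabla f|\les\Omega(Q).
\]
Put $\ell(Q)=R^{-1}\sup_{3Q}|\nabla f|$. Then $\osc_{3Q}f\les\ell(Q)+\Omega(Q)$ and $R^{-1}\osc_{3Q}\nabla f\les\Omega(Q)$.

Suppose that the first alternative in \eqref{eq:G3} fails. Then $\sup_{3Q}|f|\les\ell(Q)+\Omega(Q)$. Call $Q$ \emph{steep} for $f$ if in addition $\ell(Q)\gg\Omega(Q)$. On a steep cube there are a component $f^i$ and an index $j$ such that
\[
|f^i|\les\ell(Q)\sim R^{-1}|\partial_{x_j}f^i|\qquad\text{throughout }Q.
\]
So \eqref{eq:hardy2} with $\mu\sim R^{-1}$, together with \eqref{eq:alpha}, gives
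\[
\Big(\sum_{Q\text{ steep}}|Q|\ell(Q)^q\Big)^{1/q}\les\sum_{L\le R}\Big(\frac LR\Big)^{1+1/q}c_LL^{2-\alpha}\les c_RR^{2-\alpha}.
\]
Add to $\Omega(Q)$ the number $\ell(Q)$ for each $f$ for which $Q$ is steep. A large multiple of the result serves as $\Gamma(Q)$.

\medskip
\emph{Step 3: A stopping time.}
For $Q\in\cQ_M$ and $L\le M$, let $Q^L\in\cQ_L$ be the cube containing $Q$. Put $b_Q=\sup_Q|\partial_tg|$. Call $L$ \emph{bad} for $Q$ if
\[
\Gamma(Q^L)\ge\eta\delta(L/M)^\delta b_Q.
\]
We have $\sum_{L\le M}\delta(L/M)^\delta\le2$, while $b_Q\le\sum_{L\le M}\Gamma(Q^L)$ by \eqref{eq:G2}. So some $L$ is bad.

If $M$ is bad for $Q$, then \eqref{eq:Wint} and \eqref{eq:G2} give $M^{-4}\overline W\les(M^{-2}\Gamma(Q))^p$ on $Q$. By \eqref{eq:G1}, these cubes contribute $O(c_M^pM^{-\gamma})$ to \eqref{eq:goal}.

We sort the other cubes into families. Fix $2\le R\le M$ and $Q_*\in\cQ_R$. Let $\cF$ consist of the cubes $Q\in\cQ_M$ in $Q_*$ whose largest bad number is $R/2$, and assume that $\cF$ is nonempty. Let $(b_0,H)$ be the value of $\bD g_R$ at the center of $Q_*$, and put
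\[
b=|b_0|,\qquad h=|(b_0,H)|\ge b.
\]

Let $Q\in\cF$ and $R\le L\le M$. Then $b_Q>0$ and $\sum_{R\le L'\le M}\Gamma(Q^{L'})\le2\eta b_Q$. By \eqref{eq:G2}, $|\bD(g-g_L)|\le2\eta b_Q$ on $Q$. In particular $\sup_Q|\partial_tg_L|>\Gamma(Q^L)$. So the first alternative in \eqref{eq:G3} holds on $3Q^L$ for both $\partial_tg_L$ and $\bD g_L$. Comparing $\bD g_L$ and $\bD g_R$ with $\bD g$ at a point of $Q$, we get $b\sim b_Q$ and
\begin{align}
|\partial_tg_L-b_0|\le C\eta b,\qquad|\nabla^2g_L-H|&\le C\eta h&&\text{on }3Q^L,\label{eq:const}\\
L^2|g-g_L|+L|\nabla(g-g_L)|&\le C\eta b&&\text{on }Q,\label{eq:close}
\end{align}
where $C$ is an absolute constant. Let $Q_*^+\in\cQ_{R/2}$ contain $Q_*$. Since $R/2$ is bad, and by \eqref{eq:dec},
\begin{equation}\label{eq:b}
b\les(M/R)^\delta\Gamma(Q_*^+),\qquad b\les R^{2+2/a}.
\end{equation}

For $\mu>0$, let $\vartheta_\mu(Q)=|Q\cap\{|g|\le\mu b\}|/|Q|$. Integrating first in $t$ and using \eqref{eq:const} with $L=M$, we find $\vartheta_\mu(Q)\les\min\{1,\mu M^2\}$. So on $Q\in\cF$,
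\begin{equation}\label{eq:layer}
\overline W\les b^p\sum_{\mu\in2^\Z}\mu^{a-1}\vartheta_\mu(Q)\les M^4(M^{-2}b)^p.
\end{equation}
If $|\cR|\ge b/4$ throughout $Q$, then $M^{-4}\overline W\les|M^{-2}\cR|^p$ on $Q$. All such cubes are accounted for by the last term of \eqref{eq:goal}. Let $\cF'$ consist of the remaining cubes of $\cF$.

\medskip
\emph{Step 4: The set where $g$ and $\nabla g$ are small.}
For $Q\in\cF'$, put $\nu_Q=M^{-1}+h^{-1}\sup_Q|\nabla g|$. Define
\[
\Sigma(\mu,\nu)=\{|g|\le\mu b\}\cap\bigcup\{Q\in\cF':\nu_Q\le\nu\}.
\]
We claim that for $\mu>0$ and $0<\nu\le\infty$,
\begin{equation}\label{eq:Sigma}
|\Sigma(\mu,\nu)|\les|Q_*|\,\mu R^2\min\{1,R(\nu+\sqrt\mu)\}.
\end{equation}

Take two points $z=(t,x)\in Q$ and $z'=(t',x')$ of $\Sigma(\mu,\nu)$. Put $\tau=t'-t$ and
\[
\rho=\max\{|\tau|^{1/2},|x-x'|_\infty/2\pi\}\le R^{-1}.
\]
Let $L\in[R,M]$ be the largest dyadic number with $L\rho\le1$. The box $3Q^L$ contains $z$, $z'$, $(t,x')$ and $(t',x)$. Either $g_L=g$ or $L^{-1}<2\rho$. So by \eqref{eq:close}, at both $z$ and $z'$,
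\begin{equation}\label{eq:twopoints}
|g_L|\le\mu b+4C\eta b\rho^2,\qquad|\nabla g_L|\le\nu h+2C\eta b\rho.
\end{equation}

If $x=x'$, then \eqref{eq:const} and \eqref{eq:twopoints} give $(1-C\eta)b|\tau|\le2\mu b+8C\eta b|\tau|$. Thus each time section of $\Sigma(\mu,\nu)$ has diameter $O(\mu)$, and $|\Sigma(\mu,\nu)|\les|Q_*|\mu R^2$. For the additional factor in \eqref{eq:Sigma}, let $\nu<\infty$ and distinguish two cases.

\emph{Case 1: $|H|\ge b/(10d)$.} Then $|H|\sim h$. By polarization, there is a unit vector $e\in\R^d$ with $|H(e,e)|\gtrsim h$. Suppose that $x'=x+ye$, and put
\[
\mathcal E=\mu b+\nu h|y|+\eta(b|\tau|+hy^2).
\]
We evaluate $g_L$ at the two other corners of the rectangle, each in two ways. Expand at $(t,x')$ in space from $z$ and in time from $z'$. Expand at $(t',x)$ in space from $z'$ and in time from $z$. By \eqref{eq:const} and \eqref{eq:twopoints},
\begin{align*}
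g_L(t,x')&=\tfrac12H(e,e)y^2+O(\mathcal E)=-b_0\tau+O(\mathcal E),\\
g_L(t',x)&=\tfrac12H(e,e)y^2+O(\mathcal E)=b_0\tau+O(\mathcal E),
\end{align*}
with constants depending only on $d$. Adding and subtracting gives $hy^2+b|\tau|\les\mathcal E$. For small $\eta$ we obtain $hy^2\les\mu b+\nu h|y|$, hence $|y|\les\nu+\sqrt\mu$.

So the spatial projection of $\Sigma(\mu,\nu)$ meets each line parallel to $e$ in a set of diameter $O(\nu+\sqrt\mu)$. By Fubini's theorem, $|\Sigma(\mu,\nu)|\les\mu(\nu+\sqrt\mu)R^{1-d}$. This proves \eqref{eq:Sigma}.

\emph{Case 2: $|H|<b/(10d)$.} Here we use the equation. We have $h\le2b$, and \eqref{eq:const} gives $|\cL g|\ge b/2$ on every $Q\in\cF'$. By the definition of $\cF'$, each such $Q$ contains a point where $|g|^p\ge b/4$. On the other hand, if $Q$ meets $\Sigma(\mu,\nu)$, then $\nu\ge M^{-1}$ and
\[
\sup_Q|g|\les(\mu+\nu M^{-1}+M^{-2})b\les(\mu+\nu^2)b.
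\]
By \eqref{eq:b}, it follows that $1\les b^a(\mu+\nu^2)^p\les(R^2(\mu+\nu^2))^p$. So either $\Sigma(\mu,\nu)$ is empty or $R(\nu+\sqrt\mu)\gtrsim1$. Again \eqref{eq:Sigma} holds.

\medskip
\emph{Step 5: Averaging in space.}
We show that for $Q\in\cF'$,
\begin{equation}\label{eq:density}
\vartheta_\mu(Q)\les\mu M/\nu_Q.
\end{equation}
For $\nu_Q\les M^{-1}$, this was shown in Step 3. Assume $\nu_Q\gg M^{-1}$. For two times $t,t'$ of $Q$, the function $g(t',\cdot)-g(t,\cdot)$ is $O(bM^{-2})$ on the base of $Q$, and its Hessian is $O(h)$. So its gradient is $O(h/M)$, and therefore $\osc_Q\nabla g\les h/M$. It follows that $\mathrm{Re}(\varsigma\partial_{x_j}g)\gtrsim\nu_Qh$ on $Q$, for some $j$ and some constant $\varsigma$ of modulus $1$. Integrating first in $x_j$ gives \eqref{eq:density}.

Let $\nu_0=\max\{\mu M,M^{-1}\}\ge\sqrt\mu$. To each $Q\in\cF'$, assign the least number $\nu=2^k\nu_0$, $k\ge0$, with $\nu_Q\le\nu$. Then $\vartheta_\mu(Q)\les\mu M/\nu$, by \eqref{eq:density} if $k\ge1$ and by Step 3 if $k=0$. By \eqref{eq:Sigma},
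\begin{align*}
\sum_{Q\in\cF'}|Q|\vartheta_\mu(Q)^2&\les\sum_\nu\frac{\mu M}\nu|\Sigma(\mu,\nu)|\\
&\les|Q_*|\mu^2MR^2\sum_\nu\min\{\nu^{-1},R\}\les|Q_*|\mu^2MR^3\log\frac{2M}R.
\end{align*}
The left side is also at most $|\Sigma(\mu,\infty)|\les|Q_*|\mu R^2$. Since $0<a<\frac12$,
\[
\sum_{\mu\in2^\Z}\mu^{a-1}\min\{\mu M^{1/2}R^{3/2},\mu^{1/2}R\}\les M^{\frac12-a}R^{\frac32-a}=M^4\Big(\frac RM\Big)^{p+\frac52}R^{-2p}.
\]
Now use the first inequality in \eqref{eq:layer}, Minkowski's inequality in $L^2$, and H\"older's inequality on $Q_*$, recalling that $r\le2$. We get
\[
M^{-4}\norm{\overline W}_{L^r(\bigcup\cF')}\les|Q_*|^{1/r}\Big(\frac RM\Big)^{p+\frac52-\delta}(R^{-2}b)^p.
\]
Sum over $Q_*$ in $\ell^r$, using \eqref{eq:b} and \eqref{eq:G1}, and then sum over $R$. The total is bounded by a multiple of
\[
\sum_{R\le M}\Big(\frac RM\Big)^{p+\frac52-(p+1)\delta}c_R^pR^{-\gamma}\les c_M^pM^{-\gamma},
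\]
because $\gamma<p+\frac52$. This proves \eqref{eq:goal}.
\end{proof}

\section{Local well-posedness of (NLS)}\label{sec:LWP}

\subsection{A truncated system}

The hypotheses of Theorem \ref{thm:LWP} are covered by two cases:
\begin{itemize}
\item[(A)] $s<p+\frac12$, or $a$ is an even integer;
\item[(B)] $p+\frac12\le s<p+\frac52$.
\end{itemize}
For nonzero $u_0\in H^s$, define the envelope
\[
c_N=\sum_L\min\{L/N,N/L\}^\delta L^s\norm{P_Lu_0}_{L^2}.
\]
The map $u_0\mapsto c$ is Lipschitz from $H^s$ to $\ell^2$. Let $I=[-T,T]$, where $0<T,\epsilon<\frac13$, and set
\[
\zeta_N(t)=\varphi(t/T)\quad\text{in case (A)},\qquad\zeta_N(t)=\varphi\big(N^2\dist(t,I)/\epsilon\big)\quad\text{in case (B)}.
\]
For $\lambda\in[0,1]$ and a dyadic number $N_*$, we consider on $\R\times\M$ the system
\begin{equation}\label{eq:system}
\cL u^N=\lambda\zeta_NP_N\cN(u),\quad u^N(0)=P_Nu_0\quad(N\le N_*),\qquad u=\sum_{N\le N_*}u^N.
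\end{equation}
For $N>N_*$ we set $u^N=0$ and $\zeta_N=0$. This is an ordinary differential equation with locally Lipschitz right side, in a space of $L^2$ functions of bounded frequency. For $|t|\ge1$ it is the free equation.

To separate time frequencies, put $u^{\le K}=\sum_{N\le K}u^N$, $E_{1/2}=0$, and
\begin{equation}\label{eq:pieces}
E_K=P^t_{>16K^2}u^{\le K},\qquad u_K=P^t_{\le16K^2}(u^K+E_{K/2}).
\end{equation}
The $u_K$ have parabolic Fourier supports, and their partial sums are $u_{\le K}=P^t_{\le16K^2}u^{\le K}$.

In case (A), let $[u]_N=\norm{u^N}_Y$. In case (B), let
\[
\sigma_0=\frac1{n+1},\qquad\beta=s-\sigma_0.
\]
Split $u^N=u^N_\flat+u^N_\sharp$, where $u^N_\flat=P^t_{\le N^2/16}u^N$ for $N\ge2$ and $u^1_\flat=0$. Define
\[
[u]_N=\norm{u^N_\sharp}_Y+\norm{u^N_\flat}_{L^\infty L^2}+N^{-\sigma_0}\norm{u^N_\flat}_{q_\beta}.
\]
In both cases $[u]_N\les\norm{u^N}_Y$, by \eqref{eq:strichartz}.

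\begin{prop}\label{prop:apriori}
There is $C_0=C_0(d,a,s)$ with the following property. Given $A$, there are $\epsilon,\eta_0>0$, and given also $N_0$, there is $T>0$, such that the following holds. Assume that
\begin{equation}\label{eq:data}
\norm c_{\ell^2}\le A,\qquad\norm c_{\ell^2(N>N_0)}\le\eta_0,
\end{equation}
and that a global solution of \eqref{eq:system} satisfies
\begin{equation}\label{eq:boot}
[u]_N\le2C_0c_NN^{-s}\qquad\text{for all }N.
\end{equation}
Then \eqref{eq:boot} holds with $C_0$ in place of $2C_0$. Moreover, $u=\sum u_K$ is a parabolic decomposition of a fixed positive order, with constants independent of $\eta_0,N_0,T,\lambda,N_*$.
\end{prop}

\subsection{Nonlinear estimates}

We prove Proposition \ref{prop:apriori}. The parameters are chosen in the order $\epsilon,\eta_0,T$. We write $o(1)$ for a quantity that can be made arbitrarily small by choosing $\eta_0$ and then $T$ small. It suffices to show
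\begin{equation}\label{eq:improve}
[u]_N\le C\norm{P_Nu_0}_{L^2}+c_NN^{-s},\qquad C=C(d,a,s),
\end{equation}
and to take $C_0=C+1$. Let $C_1=C_1(d,a)$ be a large dyadic constant.

\begin{proof}[Proof of Proposition \ref{prop:apriori} in case (A)]
By \eqref{eq:strichartz}, $u=\sum u^N$ is a decomposition of any order less than $s$. Fix $0<\alpha<\min\{s,\frac4{an}\}$, so that $n/q_\alpha<2/a$. For $N\le K$ we have $P^t_{>16K^2}u^N=P^t_{>16K^2}P^{\rm mod}_{>K^2}u^N$. By \eqref{eq:modulation},
\[
\norm{E_K}_{q_\alpha}\les K^{-2/q_\alpha}\sum_{N\le K}c_NN^{\frac2a-\frac n{q_\alpha}}\les c_KK^{-\alpha}.
\]
Also $\norm{E_K}_\infty\les c_KK^{2/a}$. So $\sum u_K$ is a parabolic decomposition of order $\alpha$. The same argument gives one for each $u^{\le M}$.

Let $N>C_1N_0$ and $M=N/C_1$. We have
\[
|\cN(u)-\cN(u^{\le M})|\les(|u|^a+|u^{\le M}|^a)|u-u^{\le M}|.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:small},
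\[
\norm{\zeta_NP_N(\cN(u)-\cN(u^{\le M}))}_{Y'}\le o(1)\norm{u-u^{\le M}}_Y\le o(1)c_NN^{-s}.
\]
If $a$ is an even integer, then $P_N\cN(u^{\le M})=0$. Otherwise choose $\sigma>0$ with $s+\sigma<p+\frac12$ and $s+\sigma\le\kappa(s-\sigma)$. Since $1<q_{s+\sigma+2}<2$, Proposition \ref{prop:comp}(1) applies in each variable $x_j$ with $\gamma=s+\sigma$. By \eqref{eq:directions} and \eqref{eq:dual},
\[
\norm{\zeta_NP_N\cN(u^{\le M})}_{Y'}\les c_N^\kappa N^{-s}\le o(1)c_NN^{-s}.
\]

For $N\le C_1N_0$, Bernstein's and H\"older's inequalities give
\[
\norm{\zeta_NP_N\cN(u)}_{L^1L^2}\les T^{1/q_s}N^n\norm u^p_{q_{s/p}}\les T^{1/q_s}N_0^nc_1\le o(1)c_NN^{-s}.
\]
Now \eqref{eq:improve} follows from \eqref{eq:duhamel}.
\end{proof}

For the rest of this subsection we are in case (B) and assume \eqref{eq:data} and \eqref{eq:boot}. Since $n\ge3+2a+\frac4a>8$ and $a>\frac4n$, we have $2\sigma_0<a_*$ and $\beta>p$. Also $a\beta>\sigma_0$ and $\beta/m>\frac13>\sigma_0$, so $\kappa\beta>s$. The choice of $\sigma_0$ gives $1/q_\beta=\frac12-\sigma_0$. Thus $s<p+\frac52$ is equivalent to $\beta-2<p+1/q_\beta$, and it implies $s-1<2p+1$. By monotonicity in $\gamma$, we conclude:
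\begin{equation}\label{eq:allowed}
\begin{aligned}
&\text{\eqref{eq:range} holds with $\omega=1$ for }0<\gamma\le\max\{\beta-2,1\},\\
&\text{\eqref{eq:range} holds with $\omega=2$ for }0<\gamma\le s-1.
\end{aligned}
\end{equation}

\begin{lem}[Regularity in space]\label{lem:space}
With constants independent of $\epsilon$,
\begin{align}
\norm{P_N\cN(u)}_{L^\infty L^2}&\les c_N^\kappa N^{2-s},\label{eq:S1}\\
\norm{P_N\cN(u)}_{q_\alpha}&\les c_N^\kappa N^{2-\alpha}\qquad(-2/a\le\alpha\le\beta).\label{eq:S2}
\end{align}
The bound \eqref{eq:S1} also holds with $P^t_{\le\Lambda}u$ in place of $u$, uniformly in $\Lambda$.
\end{lem}

\begin{proof}
For each $t$, $\sum u^N(t)$ is a decomposition of order $s$, and so is $\sum(P^t_{\le\Lambda}u^N)(t)$. Let $\gamma=\max\{s-2,1\}$. Then $\gamma<s$, $\gamma<p+\frac12$, and $1<\bar q_{\gamma+2}\le2$ because $s>\frac32$. Proposition \ref{prop:comp}(2) and \eqref{eq:directions} bound the $L^{\bar q_{\gamma+2}}$ norm of $P_N\cN(u(t))$ by $O(c_N^\kappa N^{-\gamma})$. Bernstein's inequality then gives \eqref{eq:S1}, as well as \eqref{eq:S2} for $\alpha=-2/a$.

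By \eqref{eq:strichartz}, $\sum u^N$ is a spacetime decomposition of order $\beta$. By \eqref{eq:allowed}, Proposition \ref{prop:comp}(2) applies with $\gamma=\max\{\beta-2,1\}$. It gives \eqref{eq:S2} for $\alpha=\gamma+2\ge\beta$. The remaining values follow by interpolation.
\end{proof}

By \eqref{eq:duhamel} and \eqref{eq:S1}, for $N^2T\le\epsilon$ we have
\[
[u]_N\le C\norm{P_Nu_0}_{L^2}+O\big(\norm{\zeta_N}_{L^1}c_NN^{2-s}\big)\le C\norm{P_Nu_0}_{L^2}+O(\epsilon)c_NN^{-s}.
\]
We now fix $\epsilon=\epsilon(A)$ so that \eqref{eq:improve} holds for these $N$. From here on, constants may depend on $\epsilon$.

\begin{lem}[Regularity in time]\label{lem:time}
We have
\begin{equation}\label{eq:E}
\norm{E_K}_{q_\alpha}\les c_KK^{-\alpha}\qquad(-2/a\le\alpha\le s+1).
\end{equation}
In particular, $u=\sum u_K$ is a parabolic decomposition of order $\beta$. Moreover, for each $M$,
\begin{equation}\label{eq:hightime}
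P^t_{>16M^2}u=f_1+f_2,\qquad\norm{f_1}_Y+\norm{f_2}_{q_s}\les c_MM^{-s}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:elliptic}, for every $r$,
\begin{equation}\label{eq:E2}
\norm{E_K}_r\les K^{-2}\Big\|P^t_{>16K^2}\sum_{N\le K}\zeta_NP_N\cN(u)\Big\|_r.
\end{equation}
With \eqref{eq:S2}, this gives \eqref{eq:E} for $\alpha\le1$.

Suppose that \eqref{eq:E} holds up to some $\alpha\ge1$. Then $\sum u_K$ is a parabolic decomposition of order $\min\{\alpha,\beta\}$. Put $\gamma=\min\{\alpha-\frac12,s-1\}$ and $r=q_{\gamma+2}\ge2$. By Proposition \ref{prop:comp}(2) and \eqref{eq:allowed},
\begin{equation}\label{eq:timeN}
\norm{P^t_{>K^2}\cN(u)}_r\les c_KK^{-\gamma}.
\end{equation}
For fixed $t$, $\zeta_N(t)$ is non-increasing in $N$. Summation by parts shows that $\sum_{N\le K}\zeta_N(t)P_N$ is uniformly bounded on $L^r(\M)$. So $P^t_{>K^2}\cN(u)$ contributes $O(c_KK^{-\gamma-2})$ to \eqref{eq:E2}.

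In the contribution of $P^t_{\le K^2}\cN(u)$, we may replace $\zeta_N$ by $P^t_{>K^2}\zeta_N$. For any $j\ge1$,
\[
\norm{P^t_{>K^2}\zeta_N}_{L^r}\les K^{-2j}\norm{\zeta_N^{(j)}}_{L^r}\les(N/K)^{2j}N^{-2/r}.
\]
By \eqref{eq:S1} and Bernstein's inequality, $\norm{P_N\cN(u)}_{L^\infty L^r}\les c_NN^{2/r-\gamma}$. For large $j$, this contribution is therefore bounded by a multiple of
\[
K^{-2}\sum_{N\le K}(N/K)^{2j}c_NN^{-\gamma}\les c_KK^{-\gamma-2}.
\]
So \eqref{eq:E} holds up to $\min\{\alpha+\frac32,s+1\}$. Finitely many steps prove \eqref{eq:E}, and also \eqref{eq:timeN} for $\gamma=s-1$ and $r=2$.

For \eqref{eq:hightime}, take
\[
f_1=\sum_{L>M}P^t_{>16M^2}u^L_\sharp,\qquad f_2=E_M+\sum_{L>M}P^t_{>16M^2}u^L_\flat.
\]
The terms $f_1$ and $E_M$ are bounded by \eqref{eq:boot} and \eqref{eq:E}. By Bernstein's inequality, \eqref{eq:elliptic}, \eqref{eq:commutator}, \eqref{eq:timeN}, and \eqref{eq:S1},
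\begin{align*}
\norm{P^t_{>16M^2}u^L_\flat}_{q_s}&\les L^{-1}\norm{P^t_{>16M^2}(\zeta_LP_L\cN(u))}_2\\
&\les L^{-1}\big(c_MM^{1-s}+M^{-1}c_LL^{2-s}\big).
\end{align*}
Since $s>1$, the sum over $L>M$ is $O(c_MM^{-s})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori} in case (B)]
It remains to prove \eqref{eq:improve} when $N^2T>\epsilon$. For small $T$ this forces $N>C_1N_0$, so that $c_N^\kappa\le o(1)c_N$. By \eqref{eq:elliptic} and Lemma \ref{lem:space},
\[
\norm{u^N_\flat}_{L^\infty L^2}+N^{-\sigma_0}\norm{u^N_\flat}_{q_\beta}\les c_N^\kappa N^{-s}.
\]
Write $\Pi=P^t_{>N^2/16}$. We have $u^N_\sharp(0)=P_Nu_0-u^N_\flat(0)$. By \eqref{eq:duhamel}, it suffices to show
\begin{equation}\label{eq:resonant}
\norm{\Pi(\zeta_NP_N\cN(u))}_{Y'}\le o(1)c_NN^{-s}.
\end{equation}

Let $M=N/C_1$, $\tilde g=P^t_{\le16M^2}u$, and $g=u_{\le M}=P^t_{\le16M^2}u^{\le M}$. The functions $u,\tilde g,g$ and their convex combinations have parabolic decompositions of order $\beta$, uniformly in $M$. We split
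\[
\cN(u)=\big(\cN(u)-\cN(\tilde g)\big)+\big(\cN(\tilde g)-\cN(g)\big)+\cN(g).
\]

\emph{The first term.} Let $V=(|u|^a+|\tilde g|^a)\chi_{[-3T,3T]}(t)$. The cutoff $\zeta_N$ is supported in $[-3T,3T]$. So for $\norm v_Y\le1$,
\[
\Big|\int\zeta_N(\cN(u)-\cN(\tilde g))\overline{\Pi P_Nv}\Big|\les\Big(\int V|u-\tilde g|^2\Big)^{1/2}\Big(\int V|\Pi P_Nv|^2\Big)^{1/2}.
\]
The second factor is $o(1)$ by \eqref{eq:small}. The first is $O(c_NN^{-s})$ by \eqref{eq:hightime}. Here we use Lemma \ref{lem:bilinear} for $f_1$, and \eqref{eq:critical} with $\frac a{q_0}+\frac2{q_s}=1$ for $f_2$.

For the other two terms we move $\Pi$ past $\zeta_N$. By \eqref{eq:commutator} and Lemma \ref{lem:space},
\[
\norm{[\Pi,\zeta_N]P_N\cN(\tilde g)}_{L^1L^2}\les c_N^\kappa N^{-s}.
\]
Fix $\sigma\in(0,\sigma_0)$ so small that $\gamma=s+\sigma$ satisfies $\gamma\le\kappa\beta$ and $\gamma<p+\frac52$. Put $r=q_{\gamma+2}\in(1,2)$. By \eqref{eq:dual}, it suffices to prove
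\begin{equation}\label{eq:remaining}
\norm{\Pi(\cN(\tilde g)-\cN(g))}_r+\norm{\zeta_N\Pi P_N\cN(g)}_r\les c_N^\kappa N^{-\gamma}.
\end{equation}

\emph{The second term.} The function $f=\tilde g-g=P^t_{\le16M^2}(u-u^{\le M})$ satisfies $\Pi f=0$ and $\norm f_{q_\beta}\les c_NN^{-\beta}$. Write
\[
\cN(\tilde g)-\cN(g)=\int_0^1\cN'(g+\vartheta f)f\,d\vartheta
\]
and apply \eqref{eq:cancel} with $\theta=\sigma+\sigma_0<a_*$. As $\gamma-\theta=\beta$, we obtain the bound $O(c_N^{1+a_*}N^{-\gamma})$. This suffices, since $1+a_*\ge\kappa$.

\emph{The third term.} If $\gamma\le2p+1$, apply Proposition \ref{prop:comp}(1) with $y=t$.

Otherwise $2p+1<\gamma<p+\frac52$, so $a<\frac12$. Also $\gamma=\beta+\theta<\beta+a$. We apply Proposition \ref{prop:key} to $P_{\le N}$ and $P_{\le N/2}$, with $\varpi(t)=(1+M^2\dist(t,I))^{-1}$. Note that $\zeta_N\les\varpi^p$. Put $\alpha=\gamma/p$, so that $2<\alpha\le\beta$ and $\alpha<4$. It remains to check that
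\begin{equation}\label{eq:residual}
\norm{\varpi(\cL g-\lambda\cN(g))}_{q_\alpha}\les c_MM^{2-\alpha}.
\end{equation}
We may assume $N\le N_*$. By \eqref{eq:system}, $\cL g-\lambda\cN(g)$ equals $\lambda$ times
\[
(P^t_{\le16M^2}P_{\le M}-1)\cN(u)+\big(\cN(u)-\cN(g)\big)-P^t_{\le16M^2}\sum_{L\le M}(1-\zeta_L)P_L\cN(u).
\]
The first two terms satisfy \eqref{eq:residual} by Proposition \ref{prop:comp}(2), applied in all variables with the exponent $\alpha-2$. This is permitted by \eqref{eq:allowed}. For the last term, note that $\varpi(1-\zeta_L)\le\epsilon^{-1}(L/M)^2$. By the slow variation of $\varpi$ and \eqref{eq:S2}, it contributes at most a multiple of
\[
\sum_{L\le M}(L/M)^2c_LL^{2-\alpha}\les c_MM^{2-\alpha}.
\]
This proves \eqref{eq:residual}, and hence \eqref{eq:remaining} and \eqref{eq:resonant}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LWP}}

We prove the theorem in the following form.

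\begin{prop}\label{prop:LWP}
Under the hypotheses of Theorem \ref{thm:LWP}, the following holds for all sufficiently small $\beta>0$. Every element of $H^s(\M)$ has a neighborhood $\mathcal U$ and an interval $I=[-T,T]$ such that, for each $u_0\in\mathcal U$, \eqref{eq:NLS} has a unique solution
\[
u\in C(I;H^s)\cap B^\beta(I).
\]
The map $u_0\mapsto u$ is continuous from $\mathcal U$ to $C(I;H^s)$.
\end{prop}

\begin{proof}
Choose $A$, then $\eta_0$, then $N_0$ and $\mathcal U$, so that \eqref{eq:data} holds on $\mathcal U$. Take $T$ from Proposition \ref{prop:apriori}. Its proof allows $\eta_0$ and $T$ to be as small as we wish.

\medskip
\emph{Construction.}
We may assume $u_0\ne0$. Fix $N_*$. Consider the set of $\lambda\in[0,1]$ for which \eqref{eq:system} has a global solution with $[u]_N\le C_0c_NN^{-s}$ for all $N$. It contains $0$. By continuous dependence for ordinary differential equations on $[-1,1]$ and by \eqref{eq:duhamel}, it is closed. By the same facts and Proposition \ref{prop:apriori}, it is open. So it contains $1$.

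Take $\lambda=1$ and let $N_*\to\infty$. Each piece $u_K$ is uniformly bounded and has fixed compact Fourier support. Along a subsequence, all pieces converge locally uniformly, and the limits obey the same bounds. By \eqref{eq:critical}, the approximate solutions converge in $L^{q_0}_{\rm loc}$ to a function $u$ that has a parabolic decomposition with envelope $c$.

Since $q_0>p$, we can pass to the limit in the Duhamel formula for \eqref{eq:system}, in the sense of distributions. So $u$ solves \eqref{eq:NLS} on $I$, and
\begin{equation}\label{eq:tail}
\sup_{t\in I}\norm{P_Nu(t)}_{L^2}\les c_NN^{-s}.
\end{equation}
As $2<a+2<q_0$, we have $u\in L^{a+2}(I\times\M)$. Hence $P_N\cN(u)\in L^1(I;L^2)$ and $P_Nu\in C(I;L^2)$. By \eqref{eq:tail}, $u\in C(I;H^s)$.

\medskip
\emph{Uniqueness.}
Let $u,\tilde u\in C(I;H^s)\cap B^\beta(I)$ be solutions, possibly with different data. Both lie in $L^{a+2}(I\times\M)$. For an interval $J\subset I$ containing $0$, put
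\[
V=\chi_J(|u|^a+|\tilde u|^a),\qquad\varepsilon_J^2=\sup_{\norm v_Y\le1}\int V|v|^2.
\]
By \eqref{eq:small}, $\varepsilon_J\to0$ as $|J|\to0$. Let $f$ equal $u-\tilde u$ on $J$ and evolve freely outside $J$. By \eqref{eq:duhamel},
\[
\norm f_Y\les\norm{f(0)}_{L^2}+\varepsilon_J\Big(\int V|f|^2\Big)^{1/2}<\infty.
\]
The last term is at most $\varepsilon_J^2\norm f_Y$. So if $\varepsilon_J$ is small,
\begin{equation}\label{eq:lip}
\norm{u-\tilde u}_{L^\infty(J;L^2)}\les\norm{u(0)-\tilde u(0)}_{L^2}.
\end{equation}
The same argument applies around any time in $I$, which gives uniqueness.

\medskip
\emph{Continuous dependence.}
For the solutions constructed above, \eqref{eq:small} gives $\varepsilon_I=o(1)$. So \eqref{eq:lip} holds with $J=I$. If a sequence of data converges in $\mathcal U$, their envelopes converge in $\ell^2$. By \eqref{eq:tail}, the high-frequency tails of the solutions are uniformly small in $C(I;H^s)$. By \eqref{eq:lip}, the low frequencies converge.
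\end{proof}

\section{Proof of Theorem \ref{thm:ill}}\label{sec:ill}

The obstruction is a simple zero held in place by odd symmetry; compare \cite{CDW,PT}. To exclude every solution in $C([0,T];H^s)$, we first show that such a solution must be odd and depend only on $x_1$. For $a>1$ we use a relative energy, as in Struwe \cite{St}.

Suppose that $u\in C([0,T];H^s(\T^d))$ is a solution with $u_0=\varepsilon\sin x_1$. We shrink $T$ freely. Put $n=2s+4/a\ge d$ as before. Then $H^s\hookrightarrow L^{an/2}$ and $an/2=as+2\ge2(1+a)$. So $\cN(u)\in C_tL^2$ and $u\in C^1_tL^2$.

\begin{lem}\label{lem:1d}
For small $T$, the solution $u$ depends only on $(t,x_1)$ and is odd in $x_1$.
\end{lem}

\begin{proof}
For small $T$, the Duhamel map on $\T$ preserves a ball of odd functions in $L^\infty([0,T];H^1(\T))$, and it is a contraction for the $L^\infty L^2$ metric. This gives a bounded odd solution $U\in C([0,T];H^1(\T))$ with data $\varepsilon\sin x$. View $U$ as a function of $(t,x_1)$, and put $w=u-U$. Then
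\begin{equation}\label{eq:mass}
\frac d{dt}\norm w_{L^2}^2=\pm2\int(|u|^a-|U|^a)\,\mathrm{Im}(U\bar w)\,dx.
\end{equation}
If $a\le1$, then $\big||u|^a-|U|^a\big||U|\les|U|^a|w|$. Gr\"onwall's inequality gives $w=0$.

Let $a>1$. Then $\cN$ is $C^2$ on $\CC$, so it defines a $C^1$ map on $H^1(\T)$. Since $U(0)\in H^3$, the solution is classical \cite[Theorem 6.1.5]{Pa}: $U\in C_tH^3\cap C^1_tH^1$. In particular $U_t$ is bounded. Let $G(z)=\pm|z|^{a+2}/(a+2)$ and $\langle z,z'\rangle=\mathrm{Re}(z\overline{z'})$, and define
\[
\mathcal H(t)=\int\tfrac12|\nabla w|^2+G(u)-G(U)-\langle\cN(U),w\rangle\,dx.
\]
We have $-\Delta w+\cN(u)-\cN(U)=iw_t$, and $\cN'(U)$ is symmetric. Therefore
\[
\mathcal H'(t)=\int\langle\cN(u)-\cN(U)-\cN'(U)w,\,U_t\rangle\,dx.
\]
This integral, the right side of \eqref{eq:mass}, and $\mathcal H-\frac12\norm{\nabla w}_{L^2}^2$ are all $O(\int|w|^2+|w|^{a+2})$. By H\"older's and Sobolev's inequalities,
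\[
\int|w|^{a+2}\le\norm w^a_{L^{an/2}}\norm w^2_{L^{2n/(n-2)}}\les\norm w^a_{L^{an/2}}\norm w_{H^1}^2,
\]
and $\norm{w(t)}_{L^{an/2}}\to0$ as $t\to0$. So for a large constant $C$ and small $T$, the quantity $\mathcal H+C\norm w_{L^2}^2$ is comparable to $\norm w_{H^1}^2$, and its derivative is $O(\norm w_{H^1}^2)$. Again $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ill}]
By Lemma \ref{lem:1d}, we may regard $u$ as an odd function in $C([0,T];H^{a+7/2}(\T))$. Integrating the equation in time gives
\begin{equation}\label{eq:integrated}
\int_0^T\cN(u)\,dt=i(u(T)-u(0))+\int_0^Tu_{xx}\,dt\in H^{a+3/2}(\T).
\end{equation}
On an open interval $J$ centered at $0$, write $u=xv$, where $v(t,x)=\int_0^1u_x(t,\vartheta x)\,d\vartheta$. For $\vartheta\le1$, dilation by $\vartheta$ has norm at most $\vartheta^{-1/2}$ on $H^{a+5/2}(\R)$. Hence $v\in C([0,T];H^{a+5/2}(J))$.

Since $v(0,0)=\varepsilon$, we can shrink $T$ and $J$ so that $v$ stays close to $\varepsilon$. Then $k(x)=\int_0^T\cN(v(t,x))\,dt$ belongs to $H^{a+5/2}(J)$ and is bounded away from zero. The left side of \eqref{eq:integrated} equals $|x|^ax\,k(x)$ on $J$. Dividing by $k$, we find $|x|^ax\in H^{a+3/2}(J)$.

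As $a$ is not an even integer, $|x|^ax$ is not a polynomial. Its Fourier transform is therefore a nonzero multiple of $\mathrm{sgn}(\xi)|\xi|^{-a-2}$ for $\xi\ne0$. Multiplying $|x|^ax$ by a cutoff equal to $1$ near $0$ does not change this behavior as $|\xi|\to\infty$. Since $\int_1^\infty\xi^{2a+3}\xi^{-2a-4}\,d\xi=\infty$, we have a contradiction.
\end{proof}

\section*{Appendix}

The table lists the parameters that are used across several proofs.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|}
\hline
Relation & Role\\
\hline\hline
$p=1+a$,\quad $a_*=\min\{1,a\}$ & degree of $\cN$, H\"older exponent of $\cN'$\\
\hline
$n=2s+\frac4a$ & dimension in which $s$ is critical\\
\hline
$\frac{n+2}{q_\alpha}=\frac n{\bar q_\alpha}=\frac2a+\alpha$ & critical exponents, \eqref{eq:q}\\
\hline
$m=\lceil p\rceil+1$,\quad $\kappa=\min\{p,1+\frac1m\}$ & Proposition \ref{prop:comp}\\
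\hline
$\sigma_0=\frac1{n+1}$,\quad $\beta=s-\sigma_0$ & the norm $[u]_N$ in case (B)\\
\hline
$A,\ \epsilon,\ \eta_0,\ N_0,\ T$ & chosen in this order, Proposition \ref{prop:apriori}\\
\hline
\end{tabular}
\end{center}

\end{document}
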